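\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{R}/\mathbb{Z}}
\newcommand{\Ack}{\mathrm{Ack}}
\newcommand{\Enc}{\mathrm{Enc}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{claim}{Claim}
\newtheorem*{mainA}{Theorem A}
\newtheorem*{mainB}{Theorem B}

\title{A note on star-free colourings of high-dimensional permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper shows that two problems about high-dimensional permutations have answers of inverse-Ackermann type. The first asks how small the number-on-the-forehead communication complexity of a $k$-dimensional permutation of order $N$ can be. Linial, Pitassi, and Shraibman \cite{LPS} deduced from the hypergraph removal lemma that it tends to infinity, whereas the known protocols use a power of $\log N$ bits. For every $k\geq4$ we construct permutations of complexity $O(\alpha_{k-2}(N))$, where $\alpha_j$ is the inverse of the $j$-th Ackermann function. Consequently, the analogue of Gallai's theorem for Latin hypercubes has no primitive recursive bound. The second problem is the Ruzsa--Szemer\'edi problem for simplices, studied by Frankl and R\"odl \cite{FR}. For all $n>k$ we obtain a $k$-uniform hypergraph with $n$ vertices and $n^k/2^{O(\alpha_{k-2}(n))}$ edges, each of which lies in exactly one simplex. The construction resembles the nesting of layers by which Gladkova \cite{Gla} passed from tower-type to wowzer-type lower bounds for arithmetic regularity.
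\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Gallai implies that if $\Z_N^k$ is coloured with $t$ colours and $N$ is large enough, then some \emph{corner} $\{y,y+d\mathbf{e}_1,\ldots,y+d\mathbf{e}_k\}$ with $d\neq0$ is monochromatic. The original proofs gave Ackermann-type bounds on $N$. Shelah's proof of the Hales--Jewett theorem \cite{She} later supplied a bound that is primitive recursive in $k$ and $t$.

The statement makes sense when addition in $\Z_N$ is replaced by an arbitrary Latin hypercube, also known as a high-dimensional permutation \cite{LL}.

\begin{definition}[Permutations and stars]
Let $X_1,\ldots,X_{k+1}$ be sets of size $N$. A set $Q\subseteq X_1\times\cdots\times X_{k+1}$ is a \emph{$k$-dimensional permutation of order $N$} if every axis-parallel line contains exactly one point of $Q$.

For $x\notin Q$, the \emph{star centred at $x$} consists of the $k+1$ points of $Q$ on the lines through $x$. A colouring of $Q$ is \emph{star-free} if no star is monochromatic, and $\chi(Q)$ denotes the least number of colours in such a colouring.
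\end{definition}

\noindent For example, the solutions to $x_1+\cdots+x_{k+1}=0$ in $\Z_N$ form a permutation, and its stars become corners when the last coordinate is dropped.

Interest in $\chi(Q)$ comes largely from the \emph{number-on-the-forehead} model of Chandra, Furst, and Lipton \cite{CFL}. Here $k+1$ players must decide whether $x\in Q$, and player $a$ sees every coordinate of $x$ except $x_a$. The number of bits they need to broadcast in a deterministic protocol is $\log\chi(Q)+O(k)$ \cite{CFL,LPS}. (All logarithms in this paper are to base 2.) Linial, Pitassi, and Shraibman studied how small this quantity can be, and proved the following analogue of Gallai's theorem.

\begin{theorem}[Monochromatic stars \cite{LPS}]\label{thm:LPS}
Fix $k\geq2$ and $t\geq1$. Every $k$-dimensional permutation $Q$ of sufficiently large order satisfies $\chi(Q)>t$.
\end{theorem}

For $k=2$, they extended an elementary argument of Graham and Solymosi \cite{GS} to show that $\log\chi(Q)=\Omega(\log\log\log N)$. In higher dimensions their proof relies on the hypergraph removal lemma \cite{Gow,NRS,RSk}, and so inherits the Ackermann-type bounds of hypergraph regularity. On the other side, the progression-free sets of Behrend \cite{Beh} and Rankin \cite{Ran} give permutations with $\log\chi(Q)=O((\log N)^{c_k})$ for constants $0<c_k<1$; see \cite{CFL} and the refinements in \cite{HPSSS}. We are not aware of a published construction that achieves $(\log N)^{o(1)}$ in any fixed dimension.

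In view of the case $k=2$ and of Shelah's theorem, one might expect the Ackermann function to be an artefact of the proof of Theorem \ref{thm:LPS}. Section \ref{sec:proofA} shows that it is not. Let $\Ack_1(x)=2^x$, and define $\Ack_{j+1}(0)=1$ and $\Ack_{j+1}(x+1)=\Ack_j(\Ack_{j+1}(x))$, so that $\Ack_2$ is the tower function and $\Ack_3$ is the wowzer function. Write $\alpha_j(n)$ for the least integer $x\geq0$ with $\Ack_j(x)\geq n$; in particular, $\alpha_2=\log^*$.

\begin{mainA}[Permutations of inverse-Ackermann complexity]
Fix $k\geq4$. There is a constant $C$ such that for every $N\geq2$, some $k$-dimensional permutation $Q$ of order at least $N$ and less than $2N$ satisfies
$$\log\chi(Q)\leq C\alpha_{k-2}(N).$$
\end{mainA}

\noindent Thus five players can already manage with $O(\log^*N)$ bits. Equivalently, the threshold in Theorem \ref{thm:LPS} is at least $\Ack_{k-2}(\lfloor c\log t\rfloor)$ for some $c=c(k)>0$, so no primitive recursive function of $k$ and $t$ bounds it.

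The construction, set up in Section \ref{sec:construction}, has a parallel in lower bounds for arithmetic regularity. In the work of Green \cite{Gre} and Hosseini, Lovett, Moshkovitz, and Shapira \cite{HLMS}, a robustly spanning family of vectors allows a layer of fixed weight to control a long block of coordinates. Gladkova \cite{Gla}, following Conlon and Fox \cite{CF} in the graph setting, gains a level of the Ackermann hierarchy by treating a whole stack of such layers as a single block of fixed cost, whose length is set by the neighbouring block. Our recursion is analogous, with communication in place of weight. The spanning family reduces the cost of an entire protocol to a constant, at the expense of a much smaller instance of the same problem, and this nesting can be repeated once for each additional player.

Three further ingredients have clear precedents. Merging many equations into a sum of squares goes back to Behrend \cite{Beh}. Testing an equality through one coarse inner product with a codeword appears in the Ruzsa--Szemer\'edi graphs of Fischer et al.~\cite{FLNRRS}. Making linear queries to a secret-shared vector, whose entries are certified to be bits by the equation $b^2=b$, is familiar from cryptography; see for instance \cite{BBCGI}.

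Star-free colourings are closely tied to a problem in extremal set theory. A \emph{simplex} in a $k$-uniform hypergraph is a set of $k+1$ vertices all of whose $k$-subsets are edges. Suppose that there are $n$ vertices and that every edge lies in exactly one simplex. Then the number of edges is $o(n^k)$. This was proved by Ruzsa and Szemer\'edi \cite{RSz} for $k=2$ and by Frankl and R\"odl \cite{FR} for $k=3$, and it follows from the removal lemma in general. The statement implies Szemer\'edi's theorem \cite{FR} and its multidimensional version \cite{Sol}. Reversing those implications gives examples of density $\exp(-O((\log n)^{c_k}))$, and Alon and Shraibman \cite{AS} used protocols to build related hypergraphs in which every edge lies in a small positive number of simplices. Section \ref{sec:simplices} contains a proof of the following.

\begin{mainB}[Dense Ruzsa--Szemer\'edi hypergraphs]
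Fix $k\geq4$. There is a constant $C$ such that for every $n>k$, some $k$-uniform hypergraph on $n$ vertices has at least $n^k/2^{C\alpha_{k-2}(n)}$ edges, each of which lies in exactly one simplex.
\end{mainB}

\noindent In particular, this route to Szemer\'edi's theorem cannot yield primitive recursive bounds unless it uses the arithmetic origin of the hypergraph.

Theorems A and B identify the type of growth but not the exact level. The regularity method gives bounds at level $k$ at best (see the discussion in \cite{MS}), and ours are at level $k-2$. Closing this gap remains open. Our method also says nothing about $k=2$, or about permutations that come from groups.

\section{A layered construction}\label{sec:construction}

From now on fix $k\geq3$ and write $h=k+1$. Implied constants depend only on $k$, and $\|\theta\|$ is the distance from $\theta\in\T$ to $0$. The letters $\Omega$ and $W$ denote products of $h$ non-empty finite sets. We regard $\Omega\times W$ as another such product, with $a$-th factor $\Omega_a\times W_a$.

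We begin with the spanning lemma of \cite[Claim 2.1]{HLMS} and \cite[Lemma 2.1]{Gla}, stated in its dual form.

\begin{lemma}\label{lem:span}
For every $d\geq1$ there is a linear map $\Enc:\F_2^d\to\F_2^{8d}$ such that $\Enc(y)$ has more than $2d$ non-zero coordinates whenever $y\neq0$.
\end{lemma}
\begin{proof}
Choose the map uniformly at random. By Hoeffding's inequality, a given $y\neq0$ violates the conclusion with probability at most $e^{-d}$, and $2^de^{-d}<1$.
\end{proof}

Our protocols will consist of tests of one simple kind. Set $M=2^{h+5}$ and $I=\{-M/8,\ldots,M/8-1\}\subseteq\Z_M$.

\begin{definition}[Local tests]
A function from $\Omega$ to an abelian group is \emph{$r$-local} if it is a sum of functions that each depend on at most $r$ coordinates. An \emph{$r$-test} is an $r$-local function $g:\Omega\to\Z_M$, and $x$ \emph{passes} it if $g(x)\in I$. A list of tests \emph{defines} the set of points that pass all of them.
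\end{definition}

\noindent An $r$-local function can be written as $\sum_e g_e$, where $e$ ranges over the $r$-subsets of $[h]$ and $g_e$ depends only on the coordinates in $e$. There are at most $2^h$ terms in this sum.

\begin{lemma}[Rounding]\label{lem:round}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $G:\Omega\to\T$ is $r$-local, then there is an $r$-test that $x$ passes whenever $\|G(x)\|\leq1/16$ and fails whenever $\|G(x)\|\geq3/16$.
\item If $\|\theta\|\geq\eta>0$, then $\|2^l\theta\|\geq1/4$ for some integer $0\leq l\leq\log(1/\eta)$.
\item The zero set of an $r$-local function $f:\Omega\to\Z_q$ is defined by at most $1+\log q$ $r$-tests.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), round each term of $G$ to a multiple of $1/M$. This produces $g/M$ for an $r$-test $g$, with total error at most $2^h/M=1/32$. Part (ii) holds because $\|2\theta\|=2\|\theta\|$ as long as $\|\theta\|<1/4$. For (iii), apply (i) to $2^lf/q$ for $0\leq l\leq\log q$ and use (ii).
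\end{proof}

A new layer is added to a set by splitting some information about each of its points into $h$ shares.

\begin{definition}[Extensions]
Let $R\subseteq\Omega$, let $A$ be a finite abelian group, and let $\phi:R\to A$ be any function. The set
$$\{(x,w)\in\Omega\times A^h: x\in R,\ w_1+\cdots+w_h=\phi(x)\}$$
is a \emph{simple extension} of $R$ of \emph{width} $\log|A|$. An \emph{extension} of $R$ is the result of finitely many successive simple extensions (possibly none), and its width is the sum of their widths.
\end{definition}

\begin{lemma}[Properties of extensions]\label{lem:ext}
Let $S\subseteq\Omega\times W$ be an extension of $R\subseteq\Omega$ of width $\omega$.
\begin{enumerate}[label=(\roman*)]
\item If $R$ is a permutation of order $N$, then $S$ is a permutation of order $2^\omega N$.
\item For any $T\subseteq\Omega'\times\Omega$, the set $\{(y,x,w):(y,x)\in T,\ (x,w)\in S\}$ is an extension of $\{(y,x)\in T:x\in R\}$ of width $\omega$.
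\end{enumerate}
\end{lemma}
\begin{proof}
By induction it suffices to consider simple extensions. For (i), fix all coordinates except the $a$-th. Exactly one $x_a$ gives $x\in R$, and then exactly one $w_a$ gives $\sum w_i=\phi(x)$. For (ii), use the function $(y,x)\mapsto\phi(x)$.
\end{proof}

\noindent Part (ii) will be used repeatedly as follows. When a set is given by several conditions, we may replace some of them by the conditions for an extension and leave the others untouched. Our aim is to reach an extension defined by very few $k$-tests, for the following reason.

\begin{lemma}\label{lem:colour}
If a $k$-dimensional permutation $Q$ is defined by $m$ $k$-tests, then $\chi(Q)\leq M^{hm}$.
\end{lemma}
\begin{proof}
Write the tests as $g_j=\sum_{a=1}^hg_{j,a}$, where $g_{j,a}$ does not depend on coordinate $a$, and colour $y\in Q$ by the array $(g_{j,a}(y))_{j,a}$. Suppose that the star centred at $x\notin Q$ is monochromatic, and let $y^{(a)}$ be its point in direction $a$. Then $g_{j,a}(x)=g_{j,a}(y^{(a)})=g_{j,a}(y^{(1)})$ for all $j$ and $a$. Hence $x$ passes the same tests as $y^{(1)}$, which gives the contradiction $x\in Q$.
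\end{proof}

The main use of a layer is to hide a string of bits in such a way that linear functions of the string can still be tested.

\begin{definition}[Queries]
For $r\geq1$, an \emph{$r$-query in $D$ hidden bits} is a function $G:\Omega\times\{0,1\}^D\to\T$ of the form
$$G(x,b)=g(x)+\sum_{i=1}^Db_i\theta_i(x),$$
where $g$ is $r$-local and every $\theta_i$ is $(r-1)$-local. Queries $G_1,\ldots,G_m$ \emph{describe} a set $R\subseteq\Omega$ if there is a map $\beta:R\to\{0,1\}^D$ such that
\begin{itemize}
\item $G_j(x,\beta(x))=0$ for all $j$ and all $x\in R$;
\item for every other pair $(x,b)$, some $j$ satisfies $\|G_j(x,b)\|\geq1/4$.
\end{itemize}
\end{definition}

Given $D\geq1$, let $p_1<\cdots<p_D$ be the first $D$ primes exceeding $2^{h+4}D$, and let $P$ be their product. Chebyshev's estimate gives $p_D=O(D^2)$, so $\log P=O(D\log 2D)$. For $u\in\Z_P^h$ write $\bar u=u_1+\cdots+u_h$, and define
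$$B_D=\{u\in\Z_P^h:\bar u^2=\bar u\}.$$
Thus $u\in B_D$ if and only if $\bar u$ is congruent to $0$ or $1$ modulo each $p_i$. Since $\bar u^2-\bar u$ is 2-local, Lemma \ref{lem:round}(iii) shows that
\begin{equation}\label{eq:BD}
B_D\text{ is defined by }O(D\log 2D)\text{ 2-tests.}
\end{equation}
Each bit has its own prime. This will later allow several bits to be certified by one congruence.

\begin{prop}\label{prop:hide}
Suppose that $G_1,\ldots,G_m$ describe $R\subseteq\Omega$, where $G_j$ is an $r_j$-query in $D$ hidden bits. Then there are $r_j$-tests $g_j$ on $\Omega\times\Z_P^h$ such that
$$\{(x,u):u\in B_D\text{ and }(x,u)\text{ passes }g_1,\ldots,g_m\}$$
is a simple extension of $R$ of width $O(D\log 2D)$.
\end{prop}
\begin{proof}
Consider one $r$-query $G=g+\sum_ib_i\theta_i$ from the list, and write $\theta_i=\sum_e\theta_{i,e}$ with $e$ ranging over the $(r-1)$-subsets of $[h]$. Choose integers $n_{i,e}(x)$, depending only on the coordinates in $e$, such that $\|\theta_{i,e}(x)-n_{i,e}(x)/p_i\|\leq1/p_i$. Define
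$$\widetilde G(x,u)=g(x)+\sum_{i=1}^D\sum_e\sum_{a=1}^h\frac{n_{i,e}(x)u_a}{p_i}\in\T.$$
This is well defined because $p_i$ divides $P$, and it is $r$-local on $\Omega\times\Z_P^h$.

For $u\in B_D$, let $b(u)\in\{0,1\}^D$ list the residues of $\bar u$ modulo $p_1,\ldots,p_D$. Summing over $a$ first gives $\widetilde G(x,u)=g(x)+\sum_{i,e}b_i(u)n_{i,e}(x)/p_i$, and therefore
$$\big\|\widetilde G(x,u)-G(x,b(u))\big\|\leq 2^hD/p_1\leq1/16.$$
By Lemma \ref{lem:round}(i), there is an $r$-test with the following property for $u\in B_D$: it is passed if $G(x,b(u))=0$, and failed if $\|G(x,b(u))\|\geq1/4$.

Construct such a test for every query. A pair $(x,u)$ with $u\in B_D$ then passes all the tests exactly when $x\in R$ and $b(u)=\beta(x)$. By the Chinese remainder theorem, the set in the statement is therefore $\{(x,u):x\in R,\ \bar u=\phi(x)\}$, where $\phi(x)\in\Z_P$ has residues $\beta(x)$.
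\end{proof}

\section{Proof of Theorem A}\label{sec:proofA}

Proposition \ref{prop:hide} trades queries for tests, but it leaves behind the condition $u\in B_D$. We will prove two results that dispose of this condition recursively. The first yields an exponential saving, and the second turns any saving into its iterate. The first relies on a version of Behrend's argument in which the carries are hidden.

\begin{lemma}[Sum of squares]\label{lem:sos}
Let $r\geq2$ and $U\geq2$. For $1\leq l\leq L$, let $\tau_l:\Omega\to\Z$ be an $(r-1)$-local function with values in $[0,U]$ such that $\tau_l^2$ is $r$-local. Let $T_l$ be a set of at least two integers in $[0,U]$. Then $\{x:\tau_l(x)\in T_l\text{ for all }l\}$ is described by $O(\log LU)$ $r$-queries in at most $\sum_l|T_l|$ hidden bits.
\end{lemma}
\begin{proof}
Fix $l$, write $T_l=\{t_0<\cdots<t_s\}$, and put $\Delta_j=t_j-t_{j-1}$. Introduce hidden bits $b_1,\ldots,b_s$ and set
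$$\kappa=t_0+\sum_{j=1}^sb_j\Delta_j,\qquad\lambda=t_0^2+\sum_{j=1}^sb_j(t_j^2-t_{j-1}^2),\qquad E_l=\tau_l^2-2\tau_l\kappa+\lambda.$$
Expanding $\kappa^2$ with $b_j^2=b_j$, and using $t_j^2-t_{j-1}^2=\Delta_j(2t_0+\Delta_j+2\sum_{i<j}\Delta_i)$, we find that
$$E_l=(\tau_l-\kappa)^2+2\sum_{i<j}(1-b_i)b_j\Delta_i\Delta_j.$$
So $E_l\geq0$. Equality holds exactly when, for some $0\leq j\leq s$, we have $\tau_l(x)=t_j$ and the bits consist of $j$ ones followed by zeros.

Use separate bits for each $l$, and let $E=\sum_lE_l$, an integer between $0$ and $2LU^2$. It vanishes for exactly one choice of the bits if $x$ lies in the given set, and for no choice otherwise. The functions $E/2^i$ with $1\leq i\leq1+\log(2LU^2)$ are $r$-queries. They all vanish if $E=0$, and one of them equals $1/2$ if $E\neq0$.
\end{proof}

\begin{prop}\label{prop:base}
Every set defined by $n\geq2$ 2-tests has an extension of width $O(n\log n)$ that is defined by $O(\log^2n)$ 3-tests.
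\end{prop}
\begin{proof}
The point of the following claim is that the number of hidden bits depends on the number of congruences and not on the size of the moduli.

\begin{claim}
For $1\leq i\leq L$, let $f_i:\Omega\to\Z_{q_i}$ be 2-local, where $2\leq q_i\leq U$, and let $A_i\subseteq\Z_{q_i}$ satisfy $1\leq|A_i|\leq M$. Then $R=\{x:f_i(x)\in A_i\text{ for all }i\}$ has an extension of width $O(L\log LU)$ that is given by $O(\log LU)$ 3-tests together with a condition $u\in B_D$, where $D\leq h^5ML$.
\end{claim}
\begin{proof}[Proof of Claim]
Write $f_i=\sum_ef_{i,e}$, where $e$ ranges over pairs. Let $S$ be the simple extension of $R$ in which every value $f_{i,e}(x)$ is split into shares $z_{i,e,1},\ldots,z_{i,e,h}\in\Z_{q_i}$. It has width $O(L\log U)$, and it is given by the at most $h^2L$ conditions
$$-f_{i,e}(x)+\sum_az_{i,e,a}=0\quad\text{for all }i,e,\qquad\qquad\sum_{e,a}z_{i,e,a}\in A_i\quad\text{for all }i.$$

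Replace each summand on the left-hand sides by its representative in $\{0,\ldots,q_i-1\}$. Every condition then takes the form $\tau\in T$. Here $\tau$ has integer values in $[0,h^3q_i)$, and $T$ consists of the integers in this range with a permitted residue, so that $h^3\leq|T|\leq h^3M$. Moreover, $\tau$ is the sum of a 1-local function and at most one function of two coordinates. Hence $\tau$ is 2-local and $\tau^2$ is 3-local.

By Lemma \ref{lem:sos}, $S$ is described by $O(\log LU)$ 3-queries in at most $h^5ML$ hidden bits. Proposition \ref{prop:hide} now gives the claim.
\end{proof}

Apply the claim to the given set, with $q_i=M$ and $A_i=I$. At the cost of $O(\log n)$ 3-tests and width $O(n\log n)$, this leaves a condition $u\in B_D$ with $D=O(n)$.

Let $K=4h^5M$ and suppose that $D\geq K$. Divide $p_1,\ldots,p_D$ into $L=\lceil D/K\rceil\leq2D/K$ groups of at most $K$ primes, and let $q_i=D^{O(1)}$ be the product of the $i$-th group. Then $u\in B_D$ if and only if $\bar u^2-\bar u\equiv0\pmod{q_i}$ for all $i$. By the claim and Lemma \ref{lem:ext}(ii), a further extension of width $O(D\log D)$ replaces this condition by $O(\log D)$ 3-tests and a condition $u'\in B_{D'}$, where $D'\leq h^5ML\leq D/2$.

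Repeat until fewer than $K$ hidden bits remain, at which point \eqref{eq:BD} replaces the last condition by $O(1)$ tests. The number of hidden bits at least halves in each round, so summing over the rounds gives both bounds.
\end{proof}

\noindent The second result uses the spanning lemma to charge only a constant for an arbitrarily long list of tests.

\begin{prop}\label{prop:step}
Let $2\leq r<k$. Every set $R$ defined by $m\geq1$ $r$-tests has an extension of width $O(m^2)$ that is defined by $O(1)$ $(r+1)$-tests together with $O(m^2)$ 2-tests.
\end{prop}
\begin{proof}
Write the tests as $g_j=\sum_eg_{j,e}$, where $e$ ranges over the $r$-subsets of $[h]$. Let $d=m\log M$, and let $\mu_e(x)\in\{0,1\}^d$ be the concatenation of the binary expansions of $g_{1,e}(x),\ldots,g_{m,e}(x)$. Take $\Enc$ from Lemma \ref{lem:span}.

The hidden bits consist of strings $y_e\in\{0,1\}^d$ and $c_e\in\{0,1\}^{8d}$ for each $e$, and the binary digits of integers $v_1,\ldots,v_m\in[0,M/4)$. There are $D=O(m)$ of them. Writing $y_{j,e}$ for the integer encoded by the $j$-th block of $y_e$, consider the conditions
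\begin{enumerate}[label=(\alph*)]
\item $c_e=\Enc(y_e)$ for all $e$;
\item $\sum_ey_{j,e}\equiv v_j-M/8\pmod M$ for all $j$;
\item $c_e=\Enc(\mu_e(x))$ for all $e$.
\end{enumerate}
As $\Enc$ is injective, (a) and (c) force $y_e=\mu_e(x)$, and (b) then says that $g_j(x)\in I$ for all $j$. So the conditions hold for exactly one choice of the hidden bits if $x\in R$, and for no choice otherwise.

Conditions (a) and (b) form $O(m)$ affine congruences in the hidden bits, with constant coefficients and modulus $2$ or $M$. Divide each congruence by its modulus and multiply it by $2^l$ for $0\leq l\leq\log M$. This gives $O(m)$ 1-queries. They all vanish if (a) and (b) hold, and otherwise one of them has norm at least $1/4$ by Lemma \ref{lem:round}(ii).

For (c), let $\Delta(x,b)$ be the sum over $e$ of the Hamming distance between $c_e$ and $\Enc(\mu_e(x))$. Then $0\leq\Delta\leq\Lambda$, where $\Lambda=8d\binom hr$. If $c$ is a bit of $c_e$ and $\gamma(x)$ is the corresponding bit of $\Enc(\mu_e(x))$, then their contribution to $\Delta$ is $\gamma(x)+(1-2\gamma(x))c$. Since $\gamma$ depends only on the coordinates in $e$, the functions
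$$2^l\Delta/(2\Lambda),\qquad0\leq l\leq h+3,$$
are $(r+1)$-queries. They vanish if (c) holds. If (a) holds and (c) fails, then $\Delta>2d$ by Lemma \ref{lem:span}, so that $2^{-h-3}\leq\Delta/(2\Lambda)\leq1/2$. By Lemma \ref{lem:round}(ii), one of these queries then has norm at least $1/4$.

The two families of queries therefore describe $R$. Proposition \ref{prop:hide} and \eqref{eq:BD} give an extension of width $O(m\log2m)$ defined by $h+4$ $(r+1)$-tests, $O(m)$ 1-tests, and $O(m\log2m)$ 2-tests.
\end{proof}

Together, the two propositions replace $n$ 2-tests by a bounded number of 4-tests and $O(\log^4n)$ 2-tests. Repeating this on the remaining 2-tests leads to $O(\log^*n)$ 4-tests in total. That whole construction can then take the place of Proposition \ref{prop:base}, and so on. To count the rounds we use the following elementary facts, which are proved in Appendix \ref{app}.

\begin{lemma}\label{lem:alpha}
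Each $\alpha_j$ is non-decreasing and tends to infinity. For $n\geq2$, we have $1\leq\alpha_j(n)\leq\lceil\log n\rceil$ and $\alpha_{j+1}(\alpha_j(n))=\alpha_{j+1}(n)-1$.
\end{lemma}

\begin{theorem}[Compression of local tests]\label{thm:compress}
Let $4\leq r\leq k$. Every set defined by $n\geq2$ 2-tests has an extension of width $O(n\log n)$ that is defined by $O(\alpha_{r-2}(n))$ $r$-tests.
\end{theorem}
\begin{proof}
Let $3\leq r<k$ and write $\alpha=\alpha_{r-2}$. Assume that the statement holds for $r$ with the weaker bound of $O(\alpha(n)^2)$ tests, as it does for $r=3$ by Proposition \ref{prop:base}. It is enough to deduce the statement for $r+1$.

Apply this assumption and then Proposition \ref{prop:step}. We find that every set defined by $n$ 2-tests has an extension of width $O(n\log n)$ defined by $O(1)$ $(r+1)$-tests and at most
$$\psi(n)=C\alpha(n)^4$$
2-tests, where $C\geq2$ is an integer depending only on $k$. By Lemma \ref{lem:alpha}, there is a constant $n_*\geq2$ such that for all $n\geq n_*$,
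$$\psi(n)\leq n/2\qquad\text{and}\qquad\psi(\psi(n))\leq C\big\lceil\log\big(C\alpha(n)^4\big)\big\rceil^4\leq\alpha(n).$$

Set $n_0=n$ and $n_{i+1}=\psi(n_i)$. As long as $n_i\geq n_*$, apply the above to the remaining $n_i$ 2-tests, keeping the $(r+1)$-tests already obtained by means of Lemma \ref{lem:ext}(ii). Whenever $n_i\geq n_*$, we have
$$\alpha_{r-1}(n_{i+2})\leq\alpha_{r-1}(\alpha(n_i))=\alpha_{r-1}(n_i)-1,$$
so the process stops within $2\alpha_{r-1}(n)$ rounds. Each round contributes $O(1)$ $(r+1)$-tests, and fewer than $n_*$ 2-tests are left at the end. The total width is $O(\sum_in_i\log n_i)=O(n\log n)$.
\end{proof}

\noindent It remains to choose a permutation to extend. We pick one whose extension has small width compared with the logarithm of its order, so that the final order can be adjusted.

\begin{mainA}[Permutations of inverse-Ackermann complexity]
Fix $k\geq4$. There is a constant $C$ such that for every $N\geq2$, some $k$-dimensional permutation $Q$ of order at least $N$ and less than $2N$ satisfies $\log\chi(Q)\leq C\alpha_{k-2}(N)$.
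\end{mainA}
\begin{proof}
We may assume that $N$ is large, since $\chi(Q)\leq|Q|$ and $\alpha_{k-2}(N)\geq1$. For a finite abelian group $\Gamma$, let $Z(\Gamma)\subseteq\Gamma^h$ be the permutation given by $x_1+\cdots+x_h=0$. Take $s=\lceil\sqrt{\log N}\rceil$ and $\Gamma=(\Z_{2^s})^s$.

Represent the entries $x_{a,i}$ of each $x_a\in\Gamma$ by integers in $[0,2^s)$. Then $x\in Z(\Gamma)$ if and only if
$$\sum_{a=1}^hx_{a,i}\in\{0,2^s,\ldots,(h-1)2^s\}\qquad\text{for }1\leq i\leq s.$$
These sums are 1-local and their squares are 2-local. By Lemma \ref{lem:sos}, $Z(\Gamma)$ is described by $O(s)$ 2-queries in at most $hs$ hidden bits. Proposition \ref{prop:hide} and \eqref{eq:BD} then give an extension of width $O(s\log s)$ defined by $n=O(s\log s)$ 2-tests. Applying Theorem \ref{thm:compress} with $r=k$, we obtain an extension $S\subseteq\Gamma^h\times W$ of $Z(\Gamma)$ that has width $\omega=O(s\log^2s)$ and is defined by $m=O(\alpha_{k-2}(n))$ $k$-tests.

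As $N$ is large, $n\leq N$ and $\omega\leq\log N$. The group $\Gamma$ has order $2^{s^2}\geq N$, so it has a subgroup $\Gamma'$ of order $2^{\lceil\log N-\omega\rceil}$. Let $Q=S\cap((\Gamma')^h\times W)$. This is an extension of $Z(\Gamma')$ of width $\omega$, and it is defined by the restrictions of the same $m$ tests. By Lemma \ref{lem:ext}(i), $Q$ is a permutation of order $2^\omega|\Gamma'|\in[N,2N)$. Finally, Lemma \ref{lem:colour} gives $\log\chi(Q)\leq hm\log M=O(\alpha_{k-2}(N))$.
\end{proof}

\noindent The resulting protocol needs no interaction, since player $a$ simply announces $g_{j,a}(x)$ for every $j$. For $k=3$, the same proof with Proposition \ref{prop:base} in place of Theorem \ref{thm:compress} gives $\log\chi(Q)=O((\log\log N)^2)$.

\section{Hypergraphs with one simplex on every edge}\label{sec:simplices}

The passage from colourings to hypergraphs follows Solymosi \cite{Sol} and Linial, Pitassi, and Shraibman \cite{LPS}. We include the short argument.

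\begin{prop}\label{prop:hyper}
Let $Q$ be a $k$-dimensional permutation of order $N$. Then there is a $k$-uniform hypergraph with $hN$ vertices and at least $hN^k/\chi(Q)$ edges, each of which lies in exactly one simplex.
\end{prop}
\begin{proof}
Let $Q'$ be a largest class in a star-free colouring with $\chi(Q)$ colours, so that $|Q'|\geq N^k/\chi(Q)$. Take the disjoint union of $X_1,\ldots,X_h$ as the vertex set, and view each point of $Q'$ as a set of $h$ vertices. The edges are the $k$-subsets of these sets. Since $k$ coordinates determine a point of $Q$, every edge comes from exactly one point of $Q'$, and there are $h|Q'|$ edges.

No edge contains two vertices from the same $X_a$, so every simplex is a point $x$ of $X_1\times\cdots\times X_h$. Each of the $h$ lines through $x$ contains a point of $Q'$. If $x\notin Q$, these points form a monochromatic star, which is impossible. Hence $x\in Q$, and $x$ is itself the point of $Q'$ on these lines. The simplices are therefore exactly the points of $Q'$.
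\end{proof}

\begin{mainB}[Dense Ruzsa--Szemer\'edi hypergraphs]
Fix $k\geq4$. There is a constant $C$ such that for every $n>k$, some $k$-uniform hypergraph on $n$ vertices has at least $n^k/2^{C\alpha_{k-2}(n)}$ edges, each of which lies in exactly one simplex.
\end{mainB}
\begin{proof}
For $n<4h$ a single simplex suffices, provided that $C$ is large. Otherwise, apply Theorem A with $N=\lfloor n/2h\rfloor$, apply Proposition \ref{prop:hyper} to the resulting permutation, and add isolated vertices until there are $n$.
\end{proof}

These hypergraphs also limit the removal lemma in the one case needed for Szemer\'edi's theorem, that of the simplex. Let $\delta_k(\epsilon)$ be the supremum of all $\delta$ with the following property: for every $n$, any $k$-uniform hypergraph with $n$ vertices and at most $\delta n^{k+1}$ simplices can be made simplex-free by deleting at most $\epsilon n^k$ edges.

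\begin{corollary}
For every $k\geq4$ there is a $c>0$ such that $1/\delta_k(\epsilon)\geq\Ack_{k-2}(\lfloor c\log(1/\epsilon)\rfloor)$ for all sufficiently small $\epsilon>0$.
\end{corollary}
\begin{proof}
Take $c=1/(2C)$, with $C$ as in Theorem B, and let $n=\Ack_{k-2}(\lfloor c\log(1/\epsilon)\rfloor)$. The hypergraph of Theorem B has at least $\sqrt\epsilon\,n^k/h>\epsilon n^k$ simplices. They are edge-disjoint, so they cannot all be destroyed by deleting $\epsilon n^k$ edges. There are also at most $n^k$ of them, and hence $\delta_k(\epsilon)\leq1/n$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:alpha}}\label{app}

We first show by induction on $j$ that $\Ack_j(0)=1$ and $\Ack_j(x+1)\geq2\Ack_j(x)$. This is clear for $j=1$. If it holds for $j$, then $\Ack_j(y)\geq2^y\geq2y$ for every integer $y\geq1$, and taking $y=\Ack_{j+1}(x)$ gives it for $j+1$.

Thus $\Ack_j$ is strictly increasing and $\Ack_j(x)\geq2^x$. It follows that $\alpha_j$ is non-decreasing and unbounded, and that $1\leq\alpha_j(n)\leq\lceil\log n\rceil$ for $n\geq2$.

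Finally, let $n\geq2$. For $x\geq0$, the inequality $\Ack_{j+1}(x+1)=\Ack_j(\Ack_{j+1}(x))\geq n$ holds if and only if $\Ack_{j+1}(x)\geq\alpha_j(n)$. Since $\Ack_{j+1}(0)<n$, taking the least such $x$ gives $\alpha_{j+1}(n)=1+\alpha_{j+1}(\alpha_j(n))$. \qed

\end{document}
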